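\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[text={5.8in,9.5in},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}

\title[Hyperbolicity and synchronization in smooth iterated function systems]
{Hyperbolicity and synchronization in smooth iterated function systems on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

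\begin{document}

\begin{abstract}
We study iterated function systems generated by three or more diffeomorphisms of a compact manifold.
We prove that zero Lyapunov exponents of stationary measures can be removed by a $C^\infty$ small
perturbation of the diffeomorphisms and a small change of the probabilities.
A $C^\infty$ dense set of systems has finitely many ergodic stationary measures. Their exponents
depend analytically on the probabilities, and are nonzero and distinct outside a proper analytic set.
As a consequence, in every smoothness class, an open and dense set of robustly minimal systems
either synchronizes exponentially fast into finitely many clusters, or keeps any two orbits apart.
Among smooth volume preserving systems, an open and dense set has only nonzero exponents.

\noindent MSC 37H15, 37C20, 37D25
\end{abstract}

\maketitle

\section{Introduction}\label{s:i}

Let $M$ be a compact connected manifold without boundary, of dimension $d\ge2$, and let $f_0,\ldots,f_k$ be
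diffeomorphisms of $M$. We compose them in random order, using $f_a$ with probability $p_a$ at every step.
We ask two questions about the resulting iterated function system:
\begin{enumerate}[label=(\roman*)]
\item are the Lyapunov exponents of its stationary measures typically different from zero;
\item when do orbits driven by the same sequence of diffeomorphisms synchronize?
\end{enumerate}

On the circle the answers are known. Unless the maps share an invariant measure, the exponent is negative and
orbits gather in finitely many clusters \cite{ant84,klenal04,mal17}; see \cite{kko} for generic systems.
Homburg \cite{hom18} constructed, on every compact manifold, an open set of minimal systems that have negative exponents and synchronize.
In higher dimensions there are also open sets with a positive exponent. What is missing from a classification
is a proof that no open set in between consists of systems with a zero exponent.
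This is a random counterpart of the genericity problem for nonuniform hyperbolicity \cite{pescli}.

The general tools concern extremal exponents.
The invariance principle \cite{bax89,cra90,avivia} makes the smallest exponent negative when there is no common invariant measure.
It also gives nonzero extremal exponents for an open and dense set of ergodic volume preserving systems \cite{barmal20}.
It does not apply to the largest exponent of a dissipative system, or to intermediate exponents, which can pass through zero
without any invariant structure appearing.
Dolgopyat and Krikorian \cite{dolkri} obtain nonzero exponents for volume preserving systems near rotations of even dimensional spheres.
Expansion on average is known to be dense among volume preserving systems if one may add generators \cite{pot22,ell23,dewdol}.
Recent work either assumes that there are no zero exponents \cite{befr,brolee} or develops methods that tolerate them \cite{ddz,benzha}.
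For a single diffeomorphism, the standard perturbations that remove zero exponents are small only in the $C^1$ topology \cite{barbon}.

This paper removes zero exponents in the $C^\infty$ topology, on every $M$, starting from an arbitrary system with at least three generators
and without adding generators.

\subsection{Hyperbolicity of stationary measures}

Write $\cF=(f_0,\ldots,f_k)$ and let $\Delta$ be the open simplex of positive probability vectors $p=(p_0,\ldots,p_k)$.
For $\omega\in\{0,\ldots,k\}^{\mathbb N}$ put $f^n_\omega=f_{\omega_{n-1}}\circ\cdots\circ f_{\omega_0}$.
The symbol $\mathbb E$ denotes expectation for the Bernoulli measure given by $p$.

\begin{definition}
A minimal set of $\cF$ is a nonempty closed set that every $f_a$ maps into itself, and that has no smaller subset of this kind.
A probability measure $m$ is stationary if $m=\sum_a p_a (f_a)_*m$.
\end{definition}

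An ergodic stationary measure $m$ has Lyapunov exponents $\lambda_1(m)\ge\cdots\ge\lambda_d(m)$, which are the growth rates of
$Df^n_\omega(x)$ for almost all $\omega$ and $m$-almost all $x$; see \cite{via14}.
We call $m$ hyperbolic if none of them is zero.

\begin{theorem}\label{t:main}
Let $k\ge2$. There is a dense set of tuples $\cF$ in $\Diff^\infty(M)^{k+1}$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item\label{i:fin} There are finitely many minimal sets $A_\alpha$. For every $p\in\Delta$, each $A_\alpha$ carries exactly one stationary
measure $m^p_\alpha$, and there are no other ergodic stationary measures.
For every $x$, the orbit $f^n_\omega(x)$ is almost surely equidistributed for one of them.
\item\label{i:an} The exponents $\lambda_i(m_\alpha^p)$ are real analytic functions of $p\in\Delta$.
\item\label{i:hyp} For $p$ outside the zero set of a nonzero analytic function on $\Delta$, every $m_\alpha^p$ is hyperbolic
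and has $d$ distinct exponents.
\end{enumerate}
\end{theorem}

The exceptional set in \ref{i:hyp} cannot be avoided, as Proposition~\ref{p:example} shows.
The restriction to stationary measures is also needed. Bochi, Bonatti and D\'{\i}az \cite{bbd} found open sets of tuples for which the
skew product over the shift has an invariant measure with all exponents along $M$ equal to zero.

\subsection{Synchronization in minimal iterated function systems}

\begin{definition}
The tuple $\cF$ is minimal if $M$ is a minimal set. It is $C^r$-robustly minimal if all $C^r$ nearby tuples are minimal.

The pair $(\cF,p)$ has separated spectrum if there are disjoint compact intervals $J_1>\cdots>J_d$ in $\R\setminus\{0\}$ so that
$\lambda_i(m)\in J_i$ for every ergodic stationary measure $m$.
\end{definition}

Robustly minimal tuples exist on every $M$ and for every $k\ge1$ \cite{homnas}.

\begin{theorem}\label{t:synch}
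Let $k\ge2$. For Lebesgue almost every $p\in\Delta$ and every $1\le r\le\infty$, the $C^r$-robustly minimal tuples in $\Diff^r(M)^{k+1}$
contain an open and dense subset on which $(\cF,p)$ has separated spectrum and one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item\label{i:sync} {\rm Synchronization, $J_1<0$.} There are $K\ge1$ and $c>0$, and for almost all $\omega$ there are disjoint open sets
$W_1(\omega),\ldots,W_K(\omega)$ with dense union, so that
\[
\limsup_{n\to\infty}\frac1n\ln\dist(f^n_\omega(x),f^n_\omega(y))\le-c
\]
whenever $x,y$ lie in the same set. Any given point lies almost surely in the union.
One has $K=1$ if any two points can be brought arbitrarily close by compositions of the $f_a$.
\item\label{i:rep} {\rm Repulsion, $J_1>0$.} There are $\zeta,C>0$ so that for all $x\ne y$ and all $n$,
\[
\mathbb E\,\dist(f^n_\omega(x),f^n_\omega(y))^{-\zeta}\le C\dist(x,y)^{-\zeta}.
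\]
In particular, two distinct points synchronize with probability zero.
\end{enumerate}
\end{theorem}

The passage from the sign of the exponent to the behavior of pairs of orbits is well understood, see \cite{lej87,baxstr,mal17,barmal24}.
The new assertion is that the two alternatives together are dense.
For diffeomorphisms that preserve a smooth volume we need no hypothesis of minimality.

\begin{theorem}\label{t:vol}
Let $k\ge2$. For Lebesgue almost every $p\in\Delta$ there is a $C^1$ open and $C^\infty$ dense set of tuples $\cF$ in
$\Diff^\infty_{\rm vol}(M)^{k+1}$ for which $(\cF,p)$ has separated spectrum.
In particular, the Lyapunov exponents are nonzero and distinct at almost every point for the volume.
\end{theorem}

The proofs give sets that are open jointly in $\cF$ and $p$, so both theorems also hold for an open and dense set of pairs $(\cF,p)$.
We do not settle the case of two generators, or the case of an arbitrary prescribed $p$.
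We also do not decide whether $K\ge2$ can persist under perturbation.

\subsection{The induced system on the flag bundle}

Let $E$ be the compact manifold of pairs $z=(x,V)$, where $V=(V_1\subset\cdots\subset V_d)$ is a complete flag in $T_xM$.
A diffeomorphism $g$ acts on $E$ through its derivative, and we write $g(z)$ for this action.
Define $\sigma(g,z)\in\R^d$ by
\[
\sigma_1(g,z)+\cdots+\sigma_i(g,z)=\ln\big|\det Dg(x)|_{V_i}\big|,
\]
using a Riemannian metric. Then $\sigma(h\circ g,z)=\sigma(h,g(z))+\sigma(g,z)$.
The transition operator on $E$ is $P\varphi=\sum_ap_a\,\varphi\circ f_a$. For a stationary measure $\mu$ on $E$ put
\[
I(\mu)=\sum_ap_a\int\sigma(f_a,z)\,d\mu(z)\in\R^d.
\]

\begin{lemma}\label{l:lift}
Every ergodic stationary measure $m$ on $M$ is the projection of a stationary measure $\mu$ on $E$ with $I(\mu)=(\lambda_1(m),\ldots,\lambda_d(m))$.
\end{lemma}

\begin{proof}
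Let $\hat m$ project to $m$ and be the rotation invariant probability on each fiber.
By the theorems of Oseledets and Fubini, $\sigma(f^n_\omega,z)/n$ converges to the vector of exponents for almost all $\omega$ and
$\hat m$-almost all $z$. Take for $\mu$ a limit point of $\frac1n\sum_{i<n}\hat mP^i$.
\end{proof}

The proof of Theorem~\ref{t:main} has two halves.
In the first we perturb the maps at random on a sequence of scales.
At a place that an orbit visits only once, a fixed random perturbation cannot be told apart from fresh noise.
This lets us subtract a smoothing operator from $P$, in analogy with Nummelin's splitting \cite{num78}, although $P$ is purely atomic.
The result is a quantitative form of the asymptotic strong Feller property of \cite{haimat}, and then exponential convergence.
Analyticity in $p$ follows; for products of random matrices this is a theorem of Peres \cite{per91}.
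Perturbations localized along orbits have been used in \cite{kalhun,tsu05}, and the exclusion of two short cycles through one point
is borrowed from the theory of random graphs \cite{bor20}.

In the second half, analyticity allows us to let $p_k$ tend to zero.
The leading variation of an exponent is then an explicit functional of $f_k$.
We show that it is not constant by means of the center of the enveloping algebra of $\mathfrak{sl}_d$.
Three generators are needed because the system without $f_k$ must still be random.

\section{Proofs}

The proofs of Theorems~\ref{t:main} and~\ref{t:synch} are divided into the following steps:
\begin{description}
\item[{\rm 2.1}] the construction of a $C^\infty$ small random perturbation;
\item[{\rm 2.2}] an estimate showing that most points of a random orbit are isolated;
\item[{\rm 2.3}] a splitting of the transition operator;
\item[{\rm 2.4}] exponential convergence and analyticity (items~\ref{i:fin} and~\ref{i:an} of Theorem~\ref{t:main});
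\item[{\rm 2.5}] a variational lemma;
\item[{\rm 2.6}] the expansion in the probability of a rare generator (item~\ref{i:hyp} of Theorem~\ref{t:main});
\item[{\rm 2.7}] synchronization and repulsion (Theorem~\ref{t:synch}).
\end{description}
In Sections 2.1--2.4 any $k\ge1$ is allowed.

\subsection{Random perturbations}\label{ss:model}

Fix a smooth volume on $M$ and a finite atlas in which it is Lebesgue measure.
Let $\mathbb A$ be the group of affine maps $x\mapsto Ax+b$ of $\R^d$ with $\det A=1$.
It is unimodular and acts transitively on $\R^d\times\Fl$, where $\Fl$ is the manifold of complete flags in $\R^d$.
Put
\[
\tau_j=2^{j^2},\qquad\rho_j=e^{-\tau_j},\qquad\eta_j=\rho_j^{\,j}.
\]

Fix $C^\infty$ diffeomorphisms $f_0,\ldots,f_k$ and large integers $j_0,\ldots,j_k$.
For each $j$ choose a maximal $\rho_j$-separated set of centers in $M$.
A \emph{site} is a triple $e=(j,a,c)$ of a level $j\ge j_a$, a letter $a\in\{0,\ldots,k\}$ and a center $c$ of level $j$.
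To the sites we attach independent variables $t_e\in\mathbb A$, distributed by normalized Haar measure on
$\{|A-\mathrm{Id}|\le\eta_j,\ |b|\le\eta_j\}$.

Use a chart of the atlas, translated so that $c$ is the origin. Let $h_e$ be a volume preserving diffeomorphism that is supported in $B(c,4\rho_j)$,
equals $t_e$ on $B(c,3\rho_j)$, and is within $C_r\eta_j\rho_j^{-r}$ of the identity in $C^r$, for every $r$.
To obtain it, write $t_e$ as the time one map of a small affine vector field $Y$, cut off the radial primitive of the closed form
$i_Y\mathrm{vol}$, and take the time one map of the resulting divergence free field.
Let $H_{j,a}$ be the composition, in a fixed order, of the $h_e$ of level $j$ and letter $a$.
Each point is moved by a bounded number of these maps. Therefore
\[
g_a=\lim_{j\to\infty}f_a\circ H_{j_a,a}\circ H_{j_a+1,a}\circ\cdots\circ H_{j,a}
\]
exists in $\Diff^\infty(M)$, and tends to $f_a$ as $j_a\to\infty$, uniformly in the variables.
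If $f_a$ preserves the volume, so does $g_a$. Note that finer levels act first.

Write $\cG=(g_0,\ldots,g_k)$. Let $\Lambda\ge2$ be a Lipschitz constant for all $g_a^{\pm1}$ on $M$ and on $E$.
Like the constants denoted by $C$, it does not depend on the variables or on the level.
The norm of a function is the supremum norm, and that of a measure is the total variation.

\begin{lemma}\label{l:model}
Let $e=(j,a,c)$ be a site.
\begin{enumerate}[label=(\roman*)]
\item\label{m:loc} If $\dist(x,c)>5\rho_j$, the germ of $g_a$ at $x$ does not depend on $t_e$.
Changing all variables of level $j$ moves $g_a(x)$ by at most $C\eta_j$, for any $x$.
\item\label{m:ball} If $\dist(x,c)\le2\rho_j$ and all variables but $t_e$ are fixed, then $g_a(x)$ lies in a given ball of radius $\delta$ with
probability at most $C(\delta/\eta_j)^d$.
\item\label{m:tv} Fix all variables of levels other than $j$. For $z\in E$, the law of $g_a(z)$ has a density bounded by $\eta_j^{-C}$.
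The laws of $g_a(z)$ and $g_a(z')$ differ in norm by at most $C\dist(z,z')/\eta_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $g_a=G_1\circ h_e\circ G_2$. The maps $G_1,G_2$ do not depend on $t_e$, they and their inverses are bounded in $C^2$,
and $G_2$ moves points by at most $C\eta_j$. This gives \ref{m:loc}.
If $\dist(x,c)\le2\rho_j$, then $g_a=G_1\circ t_e\circ G_2$ near $x$.
Item~\ref{m:ball} follows by varying the translation part of $t_e$.
The density bound follows because $t\mapsto t(G_2(z))$ is a submersion.
For the last bound we may assume that both base points are within $2\rho_j$ of one center, since otherwise it is trivial.
Then $G_2(z')=\gamma(G_2(z))$ for some $\gamma\in\mathbb A$ within $C\dist(z,z')$ of the identity.
The laws of $t_e$ and $t_e\gamma$ differ by at most $C\dist(z,z')/\eta_j$.
\end{proof}

\subsection{Isolated positions}

Fix a large level $j$. Let $\hat\cG=(\hat g_a)$ be the tuple obtained by setting the variables of level $j$ equal to the identity.
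Through $\hat\cG$, the free group on the letters acts on $M$. A \emph{word} is a product of letters without inverses. Put
\[
R_1=\lfloor j^{1/3}\rfloor,\qquad R_2=j^3.
\]
A path $x_0,\ldots,x_N$ has the $N$ \emph{positions} $x_0,\ldots,x_{N-1}$.
Given several paths, we list all their positions, path after path.
A position is \emph{$j$-isolated} if it is more than $10\rho_j$ away from all other entries of the list.

\begin{lemma}\label{l:AB}
Almost surely, the following hold for $\hat\cG$, for all large $j$.
\begin{enumerate}
\item[$(A_j)$] For every $x$, the group elements of length at most $4R_1$ that move $x$ by at most $\rho_{j-2}$ commute with each other.
\item[$(B_j)$] If three words of length $R_2$ map a point $x$ into one ball of radius $30\rho_j$, then one of the three paths has no
$(j-1)$-isolated position.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Borel--Cantelli lemma it suffices to give summable bounds for the probabilities of failure.

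Suppose that $(A_j)$ fails for $x$ and two elements $\gamma,\gamma'$. Following their reduced expressions from $x$ and closing up, we obtain a graph
made of two loops. Its vertices are at most $8R_1$ points of $M$, and each edge $y\to y'$ carries a letter $a$ with
$\dist(\hat g_a(y),y')\le\Lambda\rho_{j-2}$.
A positive number lies in at most two of the intervals $(\rho_{i+1},10\rho_i]$. Since $R_1^2=o(j)$, there is $i\in[j/2,j-3]$ for which this interval
contains no distance between vertices. Put $\delta=\rho_{i+1}$.

Being within distance $\delta$ is now an equivalence relation on the vertices. Identify equivalent vertices.
Edges with the same letter and equivalent sources have equivalent targets, and we identify them as well.
The quotient is a connected graph with $v\le8R_1$ vertices. The letters map its fundamental group onto a group containing $\gamma$ and $\gamma'$.
So this fundamental group is not cyclic, and there are at least $v+1$ edges.
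Replace each class by a nearby point of a fixed $\delta$-net. We find $v$ net points, more than $9\rho_i$ apart, and $v+1$ conditions
$\dist(\hat g_a(y),y')\le C\delta$ with distinct pairs $(y,a)$.

For fixed data of this kind, choose for each pair $(y,a)$ a site of level $i$ and letter $a$ with center within $\rho_i$ of $y$.
Its variable affects none of the other conditions. By Lemma~\ref{l:model}, all conditions hold with probability at most $(C\delta/\eta_i)^{d(v+1)}$.
For given $i$ and $v$ there are at most $j^{CR_1}\delta^{-dv}$ choices of data. The product is at most
$j^{CR_1}\rho_{i+1}^d\eta_i^{-d(8R_1+1)}\le\rho_i$, because $\tau_{i+1}=2^{2i+1}\tau_i$. This is summable over $v$, $i$ and $j$.

Suppose that $(B_j)$ fails. Put $i=j-1$ and $\delta=\rho_j$, and move $x$ and the center $y$ of the ball to a $\delta$-net.
The three paths move by much less than $\rho_i$, and end within $C^{R_2}\delta$ of $y$.
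In each path there is then a step, and a site of level $i$ with the letter of that step, such that the center is within $2\rho_i$ of the position of that step and
more than $5\rho_i$ away from all other positions.
The net points, words, steps and sites can be chosen in at most $C^{R_2}\delta^{-2d}\rho_i^{-3d}$ ways.
Fix a choice, and fix all variables except those of the three sites.
Apart from its special step, each path follows the tuple in which the three variables are the identity.
Hence each special step must send a known point into a known ball of radius $C^{R_2}\delta$, and it depends on only its own variable.
This has probability at most $(C^{R_2}\delta/\eta_i)^{3d}$. The total is at most $C^{R_2}\rho_j^d(\rho_i\eta_i)^{-3d}\le\rho_i$.
\end{proof}

A \emph{$j$-walk} consists of $b$ paths of length $N$ with fixed initial points, driven by independent letters with law $p$.
In each path, $x_{m+1}$ is a function of the letters $\omega_0,\ldots,\omega_m$ of that path, and
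$\dist(x_{m+1},\hat g_{\omega_m}(x_m))\le C\eta_j$.

\begin{lemma}\label{l:isolated}
For $0<\theta<1$ there is $\kappa\in(0,1)$ so that the following holds for large $j$.
Assume $(A_j)$, $(B_j)$ and $\max_ap_a\le\theta$. Consider a $j$-walk with $N\ge100R_2$ and with $n=bN\le\exp(j^{5/2})$ positions.
With probability at least $1-e^{-2\kappa n}$, at least $3n/4$ of the positions are $j$-isolated.
\end{lemma}

\begin{proof}
Call a position $j$-old if it is within $20\rho_j$ of an earlier entry of the list.
The other positions are more than $20\rho_j$ apart, so an old position is within $10\rho_j$ of at most one of them.
Thus the number of positions that are not $j$-isolated is at most twice the number of $j$-old positions.
We also note that during any $2R_2$ consecutive steps, a path of a $j$-walk stays within $\rho_j$ of an exact path of $\hat\cG$.

\emph{Counting short words.}
Commuting elements of a free group lie in a cyclic subgroup, centralizers of nontrivial elements are cyclic, and $\gamma^i$ has length at least $|i|$ if $\gamma\neq1$.
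In particular a coset of a cyclic subgroup has at most $4m+1$ elements of length at most $m$.
Let $m\le2R_1$ and $x\in M$. Since $42\Lambda^{2R_1}\rho_{j-1}\le\rho_{j-2}$, property $(A_j)$ shows that at most $4m+1$ words of length $m$ map $x$ into a
given ball of radius $21\rho_{j-1}$.

Next let $vw$ be a word of length $m$, with $v$ nonempty and $\dist(vwx,wx)\le21\rho_{j-1}$.
By $(A_j)$ there are at most $4m+1$ possibilities for $\gamma=w^{-1}vw$.
Given $\gamma$ there are at most $m$ for its cyclically reduced conjugate $v$, and then $w$ lies in a given coset of the centralizer of $\gamma$.
So there are at most $(4m+1)^3$ such words.

\emph{Short returns.}
Call a position a short return if it is within $20\rho_{j-1}$ of one of the preceding $3R_2$ entries of the list.
Cut each path into windows of $R_1$ positions, the last one possibly shorter.
Take a window that is not the first of its path, and condition on the list up to the first position of the preceding window.
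By the two counts, the window contains a short return with probability at most
\[
R_1\big(3R_2(8R_1+1)+(8R_1+1)^3\big)\theta^{R_1}\le\theta^{R_1/2}.
\]
These bounds multiply over windows whose numbers in their paths have the same parity.
The probability that at least $n/(100R_1)$ windows of a given parity contain a short return is therefore at most $2^{n/R_1}\theta^{n/200}$.
Hence, for any $b$ and $N$,
\begin{equation}\label{e:short}
\text{Prob}\,(\text{more than } bR_1+n/50\text{ short returns})\le2\theta^{n/400}.
\end{equation}

\emph{Long returns.}
Apply \eqref{e:short} to three exact paths of length $R_2$ from a point $x$. Here every $(j-1)$-old position is a short return.
Outside an event of probability $2\theta^{3R_2/400}$, fewer than $R_2$ positions fail to be $(j-1)$-isolated, so that each path has an isolated position.
By $(B_j)$, the three paths then do not end in one ball of radius $30\rho_j$.
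As they are independent, a single path of length $R_2$ ends in a given such ball with probability at most $\theta^{R_2/500}$.

Now cut the given walk into windows of $R_2$ positions, and condition as before.
A $j$-old position that is not a short return lies within $20\rho_j$ of an entry on which we have conditioned.
A window that is not the first of its path contains such a position with probability at most $R_2n\theta^{R_2/500}\le\theta^{R_2/1000}$.
As in \eqref{e:short}, there are at most $bR_2+n/50$ such positions, except with probability $2\cdot2^{n/R_2}\theta^{n/10^5}$.
Outside the two exceptional events at most $6n/100$ positions are $j$-old, which proves the lemma.
\end{proof}

\subsection{Splitting the transition operator}

Let $P$ be the transition operator of $\cG$ on $E$. Write $\mathbf E_j$ for expectation over the variables of level $j$, the others being fixed.
With $\theta,\kappa$ as in Lemma~\ref{l:isolated}, put
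\[
Q=\mathbf E_jP,\qquad T=P-\kappa Q.
\]
The operator $Q$ is smoothing, by Lemma~\ref{l:model}\ref{m:tv}. The operator $T$ has norm $1+\kappa$.
The next lemma shows that its powers are nevertheless small on any function that is chosen in advance.

\begin{lemma}\label{l:moment}
Under the hypotheses of Lemma~\ref{l:isolated}, let $b$ be even, let $z\in E$, and let $\psi$ be a measurable function on $E$ with $|\psi|\le1$
that does not depend on the variables of level $j$. Then
\[
\mathbf E_j\big(T^N\psi(z)\big)^b\le2e^{-\kappa bN/2}.
\]
\end{lemma}

\begin{proof}
Let $t$ be the collection of variables of level $j$. Run $b$ paths of length $N$ in $E$ from $z$, and number their steps by $i=1,\ldots,n$.
Give step $i$ an independent copy $t^i$ of $t$ and an independent mark $\xi_i\in\{0,1\}$, which is $1$ with probability $\kappa/(1+\kappa)$.
The step uses the maps defined by $t$ if $\xi_i=0$, and those defined by $t^i$ if $\xi_i=1$.
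If $\Phi$ is the product of the values of $\psi$ at the $b$ endpoints, then
\[
\mathbf E_j\big(T^N\psi(z)\big)^b=(1+\kappa)^n\,\mathbf E\big[(-1)^{\xi_1+\cdots+\xi_n}\Phi\big],
\]
where $\mathbf E$ averages over $t$, the copies, the marks and the letters.

Let $\mathcal I$ be the set of steps whose position in $M$ is $j$-isolated. It is a function of the paths.
For $i\in\mathcal I$, consider the sites of level $j$ with center within $5\rho_j$ of the position of step $i$.
By Lemma~\ref{l:model}\ref{m:loc}, step $i$ depends on no other site of level $j$, and no other step depends on these sites.
Change $\xi_i$ to $1-\xi_i$, and exchange $t_e$ with $t^i_e$ at these sites. All paths in $E$ remain exactly the same.
This operation is thus an involution of the event $i\in\mathcal I$. On each of finitely many invariant pieces it permutes identically distributed variables.
It follows that the law of the paths given the marks, restricted to $i\in\mathcal I$, does not depend on $\xi_i$.

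For each possible value of $\mathcal I$ we may therefore average over the marks $\xi_i$, $i\in\mathcal I$, separately.
Each of them gives a factor $(1-\kappa)/(1+\kappa)$. Consequently
\[
\mathbf E_j\big(T^N\psi(z)\big)^b\le(1+\kappa)^n\,\mathbf E\Big(\frac{1-\kappa}{1+\kappa}\Big)^{\#\mathcal I}.
\]
Given $t$, the copies and the marks, the paths project to a $j$-walk. By Lemma~\ref{l:isolated} the right hand side is at most
$(1+\kappa)^{n/4}(1-\kappa)^{3n/4}+e^{-\kappa n}\le2e^{-\kappa n/2}$.
\end{proof}

To avoid a discussion of periods we use the operator $\bar P=(1+P)/2$, which has the same stationary measures as $P$.
Write $\osc(\varphi,\delta)=\sup\{|\varphi(z)-\varphi(z')|:\dist(z,z')\le\delta\}$.

\begin{definition}
A tuple of $C^\infty$ diffeomorphisms is regular if for every $\theta<1$ there are $c>0$ and integers $L,n_0\ge1$ so that
\begin{equation}\label{e:regular}
\osc(\bar P^N\varphi,e^{-n})\le e^{-cn}\|\varphi\|+\osc(\varphi,e^{-2n})
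\end{equation}
for all $p\in\Delta$ with $\max_ap_a\le\theta$, all $\varphi\in C(E)$, $n\ge n_0$ and $Ln\le N\le3Ln$.
\end{definition}

\begin{proposition}\label{p:regular}
The tuple $\cG$ is almost surely regular.
\end{proposition}

\begin{proof}
It suffices to treat one $\theta$. Let $\gamma=\kappa/(2\dim E+6)$.
For each $N$ fix a partition of unity $(\chi)$ on $E$ by at most $Ce^{\gamma N\dim E}$ functions, with supports of diameter at most $e^{-\gamma N}$
and Lipschitz constants at most $Ce^{\gamma N}$. We claim that almost surely, for all large $j$,
\begin{equation}\label{e:Y}
Y:=\sum_\chi|T^N\chi(z)|+\|\delta_zT^NQ\|\le e^{-\gamma N}\qquad\text{for all } z,\ p\text{ and }\tau_j^{3/2}\le N\le\tau_{j+1}^4.
\end{equation}
Fix the variables of levels other than $j$, and assume $(A_j)$ and $(B_j)$, which depend only on those.
The kernel $q(z,y)$ of $Q$ is bounded by $\eta_j^{-C}=e^{o(N)}$, and $\|\delta_zT^NQ\|=\int|T^Nq(\cdot,y)(z)|\,dy$.
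Lemma~\ref{l:moment} applies with $b=2j$, since $\ln\tau_{j+1}=O(j^2)$. With Minkowski's inequality it gives
$(\mathbf E_jY^b)^{1/b}\le e^{-2\gamma N}$. So $Y>e^{-\gamma N}/2$ has probability at most $(2e^{-\gamma N})^{2j}$.
As a function of $(z,p)$, the quantity $Y$ has Lipschitz constant at most $C^N$. It is therefore enough to control it on a net whose size is exponential in $N$,
with a rate independent of $j$. The sum of the probabilities over the net, over $N$ and over large $j$ is finite.
Lemma~\ref{l:AB} and the Borel--Cantelli lemma give \eqref{e:Y}.

Let $n$ be large and choose $j$ with $\tau_j^2\le n<\tau_{j+1}^2$. Let $\dist(z,z')\le e^{-n}$ and $2n/\gamma\le N\le n^2$.
The identity $P^N=T^N+\kappa\sum_{i<N}T^iQP^{N-1-i}$ yields
\[
\sum_\chi|P^N\chi(z)-P^N\chi(z')|\le2e^{-\gamma N}+\sum_{i<N}\|(\delta_z-\delta_{z'})T^iQ\|.
\]
The operator $Q$ maps functions bounded by $1$ to functions with Lipschitz constant $C/\eta_j=e^{o(n)}$, and $T$ multiplies Lipschitz constants by at most $2\Lambda$.
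The terms with $i\le n/(2\ln2\Lambda)$ thus add up to at most $e^{-n/3}$. Each remaining term is at most $2e^{-\gamma i}$, by \eqref{e:Y}.
So the left hand side is at most $e^{-c'n}$ for some $c'>0$.

Label a random point $y$ by $\chi$ with probability $\chi(y)$, and couple the labels optimally.
This gives a coupling of $\delta_zP^N$ and $\delta_{z'}P^N$ in which the points are within $e^{-2n}$, except with probability $e^{-c'n}/2$.
Hence \eqref{e:regular} holds with $P^N$ and $c'$, in the range $2n/\gamma\le N\le n^2$.
Finally, $\bar P^N$ is a binomial average of the $P^i$, in which the powers $i<N/4$ have total weight at most $e^{-N/8}$.
Take $L\ge8/\gamma$ and $c$ small.
\end{proof}

\subsection{Exponential convergence and analyticity}\label{ss:analytic}

In this section the tuple is regular. For $N\ge Ln$ write $N=Ln+2Ln+\cdots+2^{i-1}Ln+N'$ with $2^iLn\le N'\le3\cdot2^iLn$.
Applying \eqref{e:regular} with $n,2n,\ldots,2^in$ in turn, we get for $n\ge n_0$
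\begin{equation}\label{e:LY}
\osc(\bar P^N\varphi,e^{-n})\le\sum_{h\ge0}e^{-c2^hn}\big\|\bar P^{(N-2^{h+2}Ln)_+}\varphi\big\|+\osc(\varphi,e^{-N/2L}).
\end{equation}
A continuous function $u$ is called harmonic if $Pu=u$.

\begin{lemma}\label{l:structure}
There are finitely many minimal sets $Z_\alpha$ in $E$. Each carries exactly one stationary measure $\mu_\alpha$, and these are all the ergodic ones.
For $\varphi\in C(E)$, the functions $\bar P^N\varphi$ converge uniformly to
\[
\Pi\varphi=\sum_\alpha\mu_\alpha(\varphi)\,u_\alpha,
\]
where the $u_\alpha\ge0$ are H\"older continuous harmonic functions with sum $1$, and $u_\alpha=1$ on $Z_\alpha$.
The function $\Pi\varphi$ depends continuously on $p$.
\end{lemma}

\begin{proof}
By \eqref{e:LY} the sequence $\bar P^N\varphi$ is equicontinuous. Its limit points are harmonic, because $\|\bar P^{N+1}-\bar P^N\|\to0$.
As $\bar P$ is a contraction, the sequence converges. For harmonic $u$, letting $N\to\infty$ in \eqref{e:LY} gives
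\begin{equation}\label{e:harm}
\osc(u,\delta)\le C\delta^c\|u\|.
\end{equation}
The harmonic functions therefore form a space of finite dimension.
If $\mu$ is ergodic, then $\Pi\varphi=\mu(\varphi)$ almost everywhere, and hence on the support of $\mu$.
So there are finitely many ergodic measures, and their supports are disjoint.
Every support contains a minimal set and every minimal set carries an ergodic measure, so the supports are the minimal sets.
The ergodic decomposition of the stationary measure $\varphi\mapsto\Pi\varphi(z)$ gives the formula for $\Pi$.

The sets $Z_\alpha$ do not depend on $p$, and by uniqueness $\mu_\alpha$ is continuous in $p$.
The formula shows that a harmonic function is determined by its values on the $Z_\alpha$.
With the compactness provided by \eqref{e:harm}, this gives the continuity of $\Pi\varphi$.
\end{proof}

\begin{lemma}\label{l:fiber}
The functions $u_\alpha$ are constant on the fibers of $E\to M$.
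\end{lemma}

\begin{proof}
Let $u=u_\alpha$. Along a random orbit $z_n$, the sequence $u(z_n)$ is a bounded martingale. Its limit is almost surely $0$ or $1$, since $\Pi(u(1-u))=0$.
Fix $x$. By Fubini's theorem, for almost every $\omega$ this limit exists and lies in $\{0,1\}$ for Lebesgue almost every flag $V$ at $x$.

Fix such an $\omega$. Pass to a subsequence along which the orbit of $x$ converges. In orthonormal frames, write the derivative of the $n$th iterate as $O_nD_nO_n'$,
with $O_n,O'_n$ orthogonal and $D_n$ diagonal with decreasing positive entries.
We may assume that $O_n$, $O_n'$ and the ratios $(D_n)_{ii}/(D_n)_{i'i'}\le1$, $i>i'$, converge.
Let $O'=\lim O'_n$, let $V^0$ be the standard flag, and consider the flags $V$ with $O'V=BV^0$ for a lower triangular unipotent matrix $B$.
They form a connected open set of full measure. As $D_nBD_n^{-1}$ converges locally uniformly in $B$, the images of these flags converge to a limit
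that is continuous in $V$. Thus $\lim u(z_n)$, taken along the subsequence, is continuous on a connected set and almost everywhere $0$ or $1$.
It is constant. Taking the expectation over $\omega$ gives $u(x,V)=u(x,V')$ for almost all pairs, and then for all pairs.
\end{proof}

The projections $A_\alpha$ of the sets $Z_\alpha$ are therefore disjoint. They are the minimal sets in $M$.
By Lemma~\ref{l:lift}, the projections $m_\alpha$ of the $\mu_\alpha$ are the ergodic stationary measures on $M$, and
\begin{equation}\label{e:exponents}
I(\mu_\alpha)=(\lambda_1(m_\alpha),\ldots,\lambda_d(m_\alpha)).
\end{equation}
By the law of large numbers for martingales, the limit points of the empirical measures of an orbit $z_n$ are almost surely stationary.
The weight of $\mu_\alpha$ in such a limit is $\lim u_\alpha(z_n)\in\{0,1\}$.
So every regular tuple satisfies item~\ref{i:fin} of Theorem~\ref{t:main}.

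\begin{lemma}\label{l:exp}
For $0<\zeta\le\min(1,c/2)$ there are $C,\vartheta>0$, locally uniform in $p$, with
$\|\bar P^N\varphi-\Pi\varphi\|\le Ce^{-\vartheta N}\|\varphi\|_{C^\zeta}$ for all $N$.
\end{lemma}

\begin{proof}
Let $b_N$ be the supremum of $\|\bar P^N\varphi-\Pi\varphi\|$ over the unit ball of $C^\zeta$. This ball is compact in $C(E)$.
So $b_N\to0$, and $b_N$ is continuous in $p$. Let $\vartheta\le\min(c/8L,\zeta/2L)$ and put $B_N=\max_{m\le N}b_me^{\vartheta m}$.
For $\varphi$ in the unit ball, $\psi=\varphi-\Pi\varphi$ is bounded in $C^\zeta$ by \eqref{e:harm}. For all $\delta>0$,
\[
\osc(\bar P^N\psi,\delta)\le CB_Ne^{-\vartheta N}\delta^\zeta+Ce^{-\zeta N/2L},
\]
with $C$ independent of $\vartheta$. Indeed, this is trivial if $N<Ln_0$ or $\delta>e^{-n_0}$.
For $e^{-\lfloor N/L\rfloor}\le\delta\le e^{-n_0}$, use \eqref{e:LY} with $\|\bar P^m\psi\|\le B_Ne^{-\vartheta m}$.
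For smaller $\delta$, use \eqref{e:LY} with $n=\lfloor N/L\rfloor$ and $\|\bar P^m\psi\|\le2$.

The function $z\mapsto\inf_y\big(\bar P^N\psi(y)+CB_Ne^{-\vartheta N}\dist(y,z)^\zeta\big)$ is then within $Ce^{-\zeta N/2L}$ of $\bar P^N\psi$,
and its $C^\zeta$ norm is at most a constant times $B_Ne^{-\vartheta N}$. Applying $\bar P^{N_0}-\Pi$ gives
\[
b_{N+N_0}\le Cb_{N_0}B_Ne^{-\vartheta N}+Ce^{-\zeta N/2L}.
\]
Choose $N_0$ with $Cb_{N_0}\le1/4$ near the given $p$, and then $\vartheta$ with $e^{\vartheta N_0}\le2$.
We get $b_{N+N_0}e^{\vartheta(N+N_0)}\le B_N/2+2C$, so that $B_N$ is bounded.
\end{proof}

For smooth $\varphi$ and $z\in Z_\alpha$, we have $\mu_\alpha(\varphi)=\varphi(z)+\sum_N(\bar P^{N+1}\varphi-\bar P^N\varphi)(z)$.
The $N$th term is a polynomial in $p$ of degree at most $N+1$, bounded by $Ce^{-\vartheta N}$ on a small real cube.
Bernstein's inequality says that a polynomial of degree $N$ that is bounded by $1$ on $[-1,1]$ is bounded by $R^N$ inside the ellipse with foci $\pm1$
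and sum of semiaxes $R$. Applied in each variable, it shows that the series converges uniformly on a complex neighborhood of the cube.
With \eqref{e:exponents}, every regular tuple satisfies item~\ref{i:an} of Theorem~\ref{t:main}.

We need one more consequence. Let $\mathcal H$ be the space of functions on $E$ that are H\"older continuous with some exponent, and put
$S=\frac12\sum_{N\ge0}(\bar P^N-\Pi)$. On the unit ball of $C^\zeta$, the terms are $O(e^{-\vartheta N})$ in $C^0$ and $O(\Lambda^N)$ in $C^\zeta$.
By interpolation, $S$ is bounded from $C^\zeta$ to $C^{\zeta'}$ for some $\zeta'>0$. Thus
\begin{equation}\label{e:S}
S:\mathcal H\to\mathcal H,\qquad(P-1)S=\Pi-1.
\end{equation}

\subsection{A variational lemma}

Fix a linear functional $\ell$ on $\R^d$ that is not a multiple of the sum of the coordinates.
We have in mind $\lambda_i$ and $\lambda_i-\lambda_{i+1}$. For a diffeomorphism $g$, write $\varphi_g(z)=\ell(\sigma(g,z))$.
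For $A\in\SL(d,\R)$ and $V\in\Fl$, define $\sigma(A,V)$ with the Euclidean metric.
The enveloping algebra $\mathcal U$ of $\mathfrak{sl}_d(\mathbb C)$ acts on functions on $\SL(d,\R)$ by left invariant differential operators.

\begin{lemma}\label{l:algebra}
Let $\Psi$ be a smooth function and $\nu\neq0$ a finite positive measure on $\Fl$. Put
\[
F(A)=\int\big(\ell(\sigma(A,V))+\Psi(AV)\big)\,d\nu(V).
\]
There is no neighborhood of the identity in $\SL(d,\R)$ on which $X^2F=0$ for all real nilpotent matrices $X$ of rank one.
Here $X^2$ is the square in $\mathcal U$.
\end{lemma}

\begin{proof}
We use three standard theorems, for which we refer to \cite[Sections~6.3, 17.3, 23.3]{hum}.
Suppose there is such a neighborhood, and restrict all functions to it.
The span of the elements $X^2$ is invariant under conjugation. So the left ideal it generates is two-sided, and this ideal annihilates $F$.
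The algebra $\mathfrak{sl}_d$ has a basis of nilpotent matrices of rank one.
By the Poincar\'e--Birkhoff--Witt theorem, the ordered square-free monomials in this basis span the quotient by the ideal.
Hence $\mathcal UF$ has finite dimension. By Weyl's theorem on complete reducibility, every central element of $\mathcal U$ acts diagonalizably on $\mathcal UF$.

Identify weights with vectors whose coordinates add up to zero. Let $\bar\ell\ne0$ be the weight obtained by restricting $\ell$, and let
$\varrho_i=(d+1-2i)/2$. By Harish-Chandra's theorem, for each symmetric polynomial $H$ there is a central element $\Omega$ that acts on every
highest weight vector of weight $\xi$ as multiplication by $H(\xi+\varrho)$.
The $\varrho_i$ are distinct, so the differentials at $\varrho$ of the first $d$ power sums are linearly independent.
We can therefore choose $H$ with $H(\varrho)=0$ and $c:=DH(\varrho)\bar\ell\ne0$.

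Let $V^0$ be the standard flag, $\psi$ a smooth function on $\Fl$ and $s\in\R$.
The function $A\mapsto e^{s\ell(\sigma(A,V^0))}\psi(AV^0)$ is invariant under right multiplication by upper triangular unipotent matrices,
and has weight $s\bar\ell$ for right multiplication by positive diagonal matrices. So $\Omega$ multiplies it by $H(\varrho+s\bar\ell)$.
Since $\Omega$ commutes with right translations, the same holds with any flag $V$ in place of $V^0$.
Taking $s=0$ gives $\Omega\,\Psi(AV)=0$. Taking $\psi=1$ and differentiating at $s=0$ gives $\Omega\,\ell(\sigma(A,V))=c$.
Thus $\Omega F$ is a nonzero constant and $\Omega^2F=0$. This contradicts diagonalizability.
\end{proof}

\begin{lemma}\label{l:variation}
Let $\nu$ be a probability measure on $E$, let $y\in M$ lie in the support of its projection, and let $B$ be a neighborhood of $y$.
\begin{enumerate}[label=(\roman*)]
\item\label{v:base} If $\Psi\in C(M)$ is not constant on any neighborhood of $y$, there are diffeomorphisms $h$ supported in $B$, arbitrarily $C^\infty$ close to
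the identity, with $\int(\Psi\circ h-\Psi)\,d\nu\ne0$.
\item\label{v:flag} For any $\Psi\in C(E)$ there are volume preserving diffeomorphisms $h$ supported in $B$, arbitrarily $C^\infty$ close to the identity, with
$\int(\varphi_h+\Psi\circ h-\Psi)\,d\nu\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the integral vanishes for all admissible $h$ near the identity. Work in a volume preserving chart with $y=0$.
As in Section~\ref{ss:model}, extend the elements $\gamma\in\mathbb A$ near the identity from a fixed ball around $0$ to volume preserving diffeomorphisms $h_\gamma$ supported in $B$.
Let $d\gamma$ be a smooth probability density on $\mathbb A$ with small support, positive at the identity.
Over a small ball $B'$ around $0$, the measure $\bar\nu=\int(h_\gamma)_*\nu\,d\gamma$ has a smooth density $\bar\nu(x,V)$, and
$w(x)=\int\bar\nu(x,V)\,dV$ is positive there.

In case~\ref{v:base}, apply the assumption to $h\circ h_\gamma$ and average. We find that $\int\Psi\circ h\,d\bar\nu$ does not depend on $h$.
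Differentiating along the flow of a vector field $Y$ supported in $B'$ gives $\int\Psi\operatorname{div}(wY)\,dx=0$. So $\Psi$ is constant on $B'$, a contradiction.

In case~\ref{v:flag}, apply the assumption to $h_{\gamma'}\circ h\circ h_\gamma$ and average over $\gamma$ and $\gamma'$.
By the cocycle identity, $\int(\varphi_h+\bar\Psi\circ h)\,d\bar\nu$ does not depend on $h$, where
$\bar\Psi=\int(\varphi_{h_\gamma}+\Psi\circ h_\gamma)\,d\gamma$ is smooth over $B'$.
Passing to the Euclidean metric changes $\varphi_h$ by a smooth coboundary, which we absorb in $\bar\Psi$.
Hence $\int_{B'}G(x,h(x),Dh(x))\,dx$ is constant for volume preserving $h$ near the identity and supported in $B'$, where
\[
G(x,x',A)=\int\big(\ell(\sigma(A,V))+\bar\Psi(x',AV)\big)\bar\nu(x,V)\,dV
\]
is a smooth function.

For $A\in\SL(d,\R)$ near the identity, choose such an $h$ that equals $A$ near $0$.
Let $a,b$ be orthogonal unit vectors, let $\chi$ be a smooth function supported close to $0$, and let $\phi_s$ be the flow of the divergence free field
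\[
Y=N^{-2}(a\,\partial_b-b\,\partial_a)\big(\chi(x)\sin(N\langle b,x\rangle)\big).
\]
Then $Y=O(1/N)$ and $DY=-\chi\sin(N\langle b,x\rangle)\,ab^T+O(1/N)$.
Because $\langle a,b\rangle=0$, the field $\partial_s^2\phi_s|_{s=0}=DY\cdot Y$ is $O(1/N)$ in $C^1$.
Differentiate the integral for $h\circ\phi_s$ twice at $s=0$, and let $N\to\infty$. This gives
\[
\int\chi(x)^2\;\partial_s^2\,G\big(x,Ax,A(\mathrm{Id}+s\,ab^T)\big)\big|_{s=0}\,dx=0.
\]
Letting $\chi^2$ concentrate at $0$, we see that $F=G(0,0,\cdot)$ satisfies $X^2F(A)=0$ for $X=ab^T$. This contradicts Lemma~\ref{l:algebra}.
\end{proof}

\subsection{A rare generator}\label{ss:rare}

Let $k\ge2$, and fix a regular tuple $(g_0,\ldots,g_{k-1})$ with equal probabilities.
In this section $P$, $\Pi$, $S$, $Z_\alpha$, $A_\alpha$, $\mu_\alpha$ and $u_\alpha$ refer to this subsystem.
We add a generator $g$ and use the probabilities
\[
p(s)=\frac1{1+s}\Big(\frac1k,\ldots,\frac1k,s\Big),\qquad s>0.
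\]
Write $U\psi=\psi\circ g$ and
\[
\cL=P-1+s(U-1),\qquad\varphi=\frac1k\sum_{a<k}\varphi_{g_a}+s\varphi_g.
\]
A measure $\mu$ on $E$ is stationary for the full system if and only if $\mu(\cL\psi)=0$ for all continuous $\psi$. In that case $\mu(\varphi)=(1+s)\,\ell(I(\mu))$.

Write $\alpha\to\beta$ if $u_\beta$ is positive somewhere on the orbit of $Z_\alpha$ under the full system.
By Lemma~\ref{l:structure}, this means that the closure of that orbit contains $Z_\beta$.
Call $\cC=\{\beta:\alpha\to\beta\}$ a \emph{closed class} if $\beta\to\alpha$ for all its elements.
Every nonempty closed invariant set contains some $Z_\beta$. So the minimal sets $Z$ of the full system correspond to the closed classes:
$Z$ contains $Z_\beta$ for $\beta\in\cC$, and $u_\beta=0$ on $Z$ for $\beta\notin\cC$.
A \emph{$\cC$-measure} is a stationary measure $\mu$ of the full system with $\mu(u_\beta)=0$ for all $\beta\notin\cC$.
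The stationary measures on $Z$ are examples.

Each relation $\alpha\to\beta$ is an open condition on $g$.
Thus every nonempty open subset of $\Diff^\infty(M)$ contains a nonempty open set $\cW$ on which all these relations are constant.

\begin{proposition}\label{p:rare}
Let $\cC$ be a closed class on $\cW$. There is a nonempty open set of $g\in\cW$ with the following property:
for some $s>0$, every $\cC$-measure $\mu$ has $\mu(\varphi)\ne0$.
\end{proposition}

\begin{proof}
Limits of $\cC$-measures are $\cC$-measures, so the property is open. It suffices to find one such $g$.

\emph{Formal series.}
We use formal Laurent series in $s$, with finitely many negative powers and with coefficients in $\R$ or in $\mathcal H$.
An identity between such series holds for sufficiently long truncations up to any prescribed power of $s$, uniformly on $E$.
We integrate identities against measures in this sense.
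Let $\Gamma=\sum_{i\ge0}s^i((U-1)S)^i$. By \eqref{e:S} we have $\cL S=\Pi-\Gamma^{-1}$, so that
\begin{equation}\label{e:cohom}
\psi+\cL S\Gamma\psi=\Pi\Gamma\psi
\end{equation}
for every series $\psi$. Put
\[
\xi_\beta=s^{-1}u_\beta+S\Gamma(U-1)u_\beta,\qquad\Theta_{\alpha\beta}=\mu_\alpha\big(\Gamma(U-1)u_\beta\big).
\]
Since $\cL u_\beta=s(U-1)u_\beta$, equation \eqref{e:cohom} gives
\begin{equation}\label{e:xi}
\cL\xi_\beta=\sum_\alpha\Theta_{\alpha\beta}u_\alpha.
\end{equation}
By Lemma~\ref{l:fiber}, all coefficients of $\xi_\beta$ are functions on $M$.
From now on $\Theta$ is the matrix with indices $\alpha,\beta\in\cC$, and $\mathbf 1$ is the vector with all entries $1$.

\emph{The kernel of $\Theta$ is spanned by $\mathbf1$.}
Let $Z$ be the minimal set of the class. The operators $U$, $S$ and $\Gamma$ preserve the property of vanishing on $Z$, and $\sum_{\beta\in\cC}u_\beta=1$ on $Z$.
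Hence $\Theta\mathbf1=0$.

If the kernel were larger, it would contain a vector $v\ne0$ with one entry equal to zero.
By \eqref{e:xi}, the series $\xi=\sum v_\beta\xi_\beta$ satisfies $\cL\xi=0$ on $Z$.
Multiply it by a power of $s$ so that it starts at order zero.
Its leading coefficient $\xi^0$ is a combination of the $u_\beta$, $\beta\in\cC$, in which some coefficient is zero and some other is not. So $\xi^0$ is not constant on $Z$.
By minimality and compactness there are $n$ and $\delta>0$ so that every point of $Z$ is mapped into $\{\xi^0<\max_Z\xi^0-\delta\}$ by a word of length at most $n$.
Take a truncation $\xi^s$ with $\cL\xi^s=O(s^{n+1})$ on $Z$, and a point where $\xi^s$ is maximal on $Z$.
Within $n$ steps from that point, the expected value of $\xi^s$ drops by $O(s^{n+1})$.
But for small $s$ some word, of probability at least $(s/2)^n$, lowers $\xi^s$ by $\delta/2$, and no word raises it. This is a contradiction.

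\emph{The limit of the $\cC$-measures.}
The adjugate of $\Theta$ therefore has equal rows $(c_\alpha)\ne0$, and $\sum_\alpha c_\alpha\Theta_{\alpha\beta}=0$.
The coefficients of the power series $c_\alpha$ are continuous in $g$, since $S$ and composition with $g$ are continuous between H\"older spaces, with a loss of exponent.
So the order of $c_\alpha$ is upper semicontinuous in $g$. Shrink $\cW$ so that all these orders are constant, and let $\alpha_0$ be an index with least order.

For any $g\in\cW$, let $\mu^s$ be $\cC$-measures and put $\pi^s_\alpha=\mu^s(u_\alpha)$. This is a probability vector on $\cC$.
By \eqref{e:xi}, $\sum_\alpha\pi^s_\alpha\Theta_{\alpha\beta}$ vanishes to all orders in $s$.
The minor obtained by deleting row and column $\alpha_0$ has determinant $c_{\alpha_0}\neq0$.
Solving the equations gives $\pi^s_\alpha=r_\alpha\pi^s_{\alpha_0}+O(s)$, where $r_\alpha$ is the constant term of $c_\alpha/c_{\alpha_0}$.
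As the entries add up to $1$, the vector $\pi^s$ converges to a vector $\pi(g)$ with $\pi_{\alpha_0}(g)>0$.
Limits of $\mu^s$ are stationary for the subsystem, so
\begin{equation}\label{e:limit}
\mu^s\to\sum_{\alpha\in\cC}\pi_\alpha(g)\mu_\alpha\quad\text{as }s\to0,\qquad\pi_{\alpha_0}(g)>0.
\end{equation}
The computation also shows that $\sum r_\alpha\ne0$. Thus $\sum c_\alpha\neq0$, and $\mathbf1$ is not in the image of $\Theta$.

\emph{Varying the generator.}
Fix $g\in\cW$. By the last remark we can write $(\mu_\alpha(\Gamma\varphi))_{\alpha\in\cC}=\Theta v+\iota\mathbf1$, with real Laurent series $v_\beta$ and $\iota$.
If $\cC$ has one element, take $v=0$. Put
\[
\Psi=S\Gamma\varphi-\sum_{\beta\in\cC}v_\beta\xi_\beta=\sum_is^i\Psi_i.
\]
The $\Psi_i$ with $i<0$ are functions on $M$. By \eqref{e:cohom} and \eqref{e:xi},
\begin{equation}\label{e:poisson}
\varphi+\cL\Psi=\iota+\sum_{\beta\notin\cC}w_\beta u_\beta
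\end{equation}
for some real Laurent series $w_\beta$. So $\mu^s(\varphi)$ has the asymptotic expansion $\iota$, for any $\cC$-measures $\mu^s$.
If $\iota\neq0$, then $g$ has the required property.

Suppose that $\iota=0$. Choose $y\in g(A_{\alpha_0})$.
Let $i$ be the least negative index for which $\Psi_i$ is not constant near $y$, and let $i=0$ if there is none.
Take a ball $B$ around $y$ on which all coefficients of lower order are constant, and which misses $g(A_\alpha)$ for $\alpha\ne\alpha_0$.
For $h$ supported in $B$, put
\[
\Phi_h=\Psi_i\circ h-\Psi_i\ \text{ if } i<0,\qquad\Phi_h=\varphi_h+\Psi_0\circ h-\Psi_0\ \text{ if } i=0.
\]
Lemma~\ref{l:variation}, with $\nu=g_*\mu_{\alpha_0}$, provides $h$ with $g'=h\circ g\in\cW$ and $\mu_{\alpha_0}(\Phi_h\circ g)\ne0$.
Let $\varphi'$ and $\cL'$ be defined with $g'$. Then
\[
\varphi'+\cL'\Psi=\varphi+\cL\Psi+s\,(\varphi_h+\Psi\circ h-\Psi)\circ g,
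\]
and the last term starts with $s^{i+1}\Phi_h\circ g$.
Integrate against any $\cC$-measures $\mu^s$ for $g'$. By \eqref{e:poisson}, and by \eqref{e:limit} for $g'$,
\[
\mu^s(\varphi')=s^{i+1}\big(\pi_{\alpha_0}(g')\,\mu_{\alpha_0}(\Phi_h\circ g)+o(1)\big).
\]
Hence $g'$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take nonempty open sets $\cW_0,\ldots,\cW_k$ in $\Diff^\infty(M)$.
For $a<k$ choose $f_a$ and $j_a$ so that the random map $g_a$ always lies in $\cW_a$.
Let $f_k$ run through a countable dense set, and $j_k$ through all sufficiently large integers.
By Proposition~\ref{p:regular} and Fubini's theorem, we can fix a regular tuple $(g_0,\ldots,g_{k-1})$ so that $(g_0,\ldots,g_k)$ is almost surely regular
for each of these countably many choices. In particular, $(g_0,\ldots,g_{k-1},g)$ is regular for a dense set of $g$.

Inside $\cW_k$, apply Proposition~\ref{p:rare} in turn to each closed class and to each of the functionals $\lambda_i$ and $\lambda_i-\lambda_{i+1}$.
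Choose $g$ in the resulting open set so that the full tuple is regular. Items~\ref{i:fin} and~\ref{i:an} hold by Section~\ref{ss:analytic}.
For each minimal set of the full tuple and each of the functionals, \eqref{e:exponents} gives an analytic function on $\Delta$ that is nonzero at some $p(s)$.
Since $\Delta$ is connected, the product of these finitely many functions is not identically zero. This proves \ref{i:hyp}.
\end{proof}

\subsection{Synchronization and repulsion}\label{ss:synch}

We now prove Theorem~\ref{t:synch}.
Take a countable dense set of tuples as constructed above. It is dense in $\Diff^r(M)^{k+1}$ for every $r$.
The union of their exceptional sets has measure zero. Fix $p$ outside it.

If one of these tuples is minimal, it has a unique stationary measure $\mu$ on $E$, and the entries of $I(\mu)$ are nonzero and distinct.
Choose disjoint compact intervals $J_i\not\ni0$ with $I_i(\mu)$ in their interiors.
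Limits of stationary measures are stationary. So for all $C^1$ nearby tuples and nearby probabilities,
\begin{equation}\label{e:open}
I(\mu')\in J_1\times\cdots\times J_d\quad\text{for every stationary measure }\mu'\text{ on }E.
\end{equation}
Thus a condition of the form \eqref{e:open} holds on an open and dense set of robustly minimal tuples. By Lemma~\ref{l:lift} it implies separated spectrum.
It remains to derive the two alternatives from \eqref{e:open}. The arguments are standard, and we include them for completeness.

For some $n_0$, the number $\mathbb E\ln|Df^{n_0}_\omega v|$ has the sign of $J_1$ for all unit vectors $v$.
Otherwise, time averages started from offending vectors would accumulate on a stationary measure that violates \eqref{e:open}.
For small $\zeta>0$ it follows that
\begin{equation}\label{e:moments}
\sup_{|v|=1}\mathbb E|Df^{n_0}_\omega v|^{\zeta}<1\ \text{ if }J_1<0,\qquad\sup_{|v|=1}\mathbb E|Df^{n_0}_\omega v|^{-\zeta}<1\ \text{ if }J_1>0.
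\end{equation}

Let $J_1>0$. Comparing nearby points with tangent vectors, we find $\gamma<1$ and $C$ with
$\mathbb E\dist(f^{n_0}_\omega(x),f^{n_0}_\omega(y))^{-\zeta}\le\gamma\dist(x,y)^{-\zeta}+C$.
Iteration gives the bound in \ref{i:rep}, and Fatou's lemma excludes synchronization.

Let $J_1<0$. Iterate \eqref{e:moments} and bound the norm of the derivative by a sum over an orthonormal basis. This gives $n_1$ and $\delta>0$ with
$\mathbb E\operatorname{Lip}(f^{n_1}_\omega|_{B(x,\delta)})^\zeta\le1/2$ for all $x$.
Let $Y_m$ be the product of these Lipschitz constants over the first $m$ blocks of length $n_1$ in the orbit of $x$.
Then $2^mY_m^\zeta$ is a nonnegative supermartingale. Its supremum $Y^*$ is almost surely finite, and is at most $2$ with probability at least $1/2$.
After $m$ blocks, the ball of radius $\delta(Y^*)^{-1/\zeta}$ around $x$ is mapped into a ball of radius $\delta2^{-m/\zeta}$.

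Call two points equivalent for $\omega$ if they satisfy the inequality in \ref{i:sync} with $c=\ln2/(\zeta n_1)$.
We have shown that each point lies almost surely in the interior of its class.
Also, points within $\delta_0=\delta2^{-1/\zeta}$ of each other are equivalent with probability at least $1/2$.
Let $K_0$ bound the size of $\delta_0$-separated sets. Among $K_0+1$ given orbits, two are within $\delta_0$ at each time.
By L\'evy's zero-one law, two of them are almost surely equivalent.

So the number $K(\omega)$ of classes that meet a fixed countable, dense, forward invariant set is at most $K_0$.
It does not decrease under the shift, and is therefore almost surely constant. Let the $W_i(\omega)$ be the interiors of these classes.
If any two points can be brought arbitrarily close, then by compactness any two points are equivalent with a probability that is bounded from below.
The zero-one law then gives $K=1$. This proves Theorem~\ref{t:synch}.

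\section{Volume preserving iterated function systems}

\begin{proof}[Proof of Theorem~\ref{t:vol}]
Use the given volume in Section~\ref{ss:model}, so that the random maps $g_a$ are volume preserving.
For a regular volume preserving tuple, the normalized volume is a stationary measure of full support.
The finitely many disjoint closed sets $A_\alpha$ therefore cover $M$. As $M$ is connected, the tuple is minimal.

This applies to the subsystem in Section~\ref{ss:rare}. There is one index $\alpha$, so $v=0$ and $\Psi$ has no terms of negative order.
Only part~\ref{v:flag} of Lemma~\ref{l:variation} is used, and it gives a volume preserving $h$.
Proposition~\ref{p:rare} and Theorem~\ref{t:main} therefore hold within $\Diff^\infty_{\rm vol}(M)$.
The tuples obtained are regular, and hence minimal.
As in Section~\ref{ss:synch}, for almost every $p$ a dense set of tuples has $C^1$ neighborhoods on which \eqref{e:open} holds.
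The last assertion follows by decomposing the volume into ergodic stationary measures.
\end{proof}

\section{An example on the torus}

We end with an example in which a change of the probabilities leads from one alternative of Theorem~\ref{t:synch} to the other.
On $\mathbb T^2=\R^2/\mathbb Z^2$ let
\begin{align*}
f_0(x,y)&=\Big(x+\frac{\sin2\pi x}{4\pi},\,y+\frac{\sin2\pi y}{4\pi}\Big),&f_1(x,y)&=\Big(x+\frac1\pi,\,y+\frac1{\sqrt2\,\pi}\Big),\\
f_2(x,y)&=(2x+y,\,x+y),&f_3(x,y)&=(x+y,\,x+2y).
\end{align*}
The pair $(f_0,f_1)$ is taken from \cite[Section~3.1]{hom18}. It is shown there that this pair is $C^1$-robustly minimal and has a unique stationary measure,
with negative exponents.

\begin{proposition}\label{p:example}
There are a compact segment in $\Delta$, a neighborhood of $(f_0,\ldots,f_3)$ in $\Diff^\infty(\mathbb T^2)^4$, and a dense set of tuples in this neighborhood with the
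following properties. The system is minimal. It displays synchronization at one end of the segment and repulsion at the other.
The largest exponent vanishes on a finite nonempty subset of the segment, and at all other points of the segment one of the two alternatives holds.
\end{proposition}

\begin{proof}
For $p=(\frac12,\frac12,0,0)$, every stationary measure $\mu$ on $E$ has $I_1(\mu)<0$, since $I_1(\mu)$ is at most the largest exponent.
The matrices of $f_2$ and $f_3$ are hyperbolic and have no common eigendirection.
So for $p=(0,0,\frac12,\frac12)$, Furstenberg's theorem \cite[Chapter~6]{via14} gives $I_1(\mu)>0$ for every stationary $\mu$.
Both inequalities persist for nearby tuples and nearby probabilities. Choose the ends of the segment in $\Delta$ close to these two vectors.
All nearby tuples are minimal, and the regular ones are dense by Proposition~\ref{p:regular}.
For a regular tuple, $\lambda_1$ is analytic along the segment and changes sign, so it has a finite nonempty set of zeros.
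Elsewhere the argument of Section~\ref{ss:synch} applies, as it uses only the sign of $I_1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ant84}
V.A. Antonov.
\newblock Modeling of processes of cyclic evolution type. Synchronization by a random signal.
\newblock {\em Vestnik Leningrad. Univ. Mat. Mekh. Astronom.} 2:67--76, 1984.

\bibitem{avivia}
A. Avila, M. Viana.
\newblock Extremal Lyapunov exponents: an invariance principle and applications.
\newblock {\em Invent. Math.} 181:115--189, 2010.

\bibitem{barbon}
A.T. Baraviera, C. Bonatti.
\newblock Removing zero Lyapunov exponents.
\newblock {\em Ergod. Th. Dyn. Systems} 23:1655--1670, 2003.

\bibitem{barmal20}
P.G. Barrientos, D. Malicet.
\newblock Extremal exponents of random products of conservative diffeomorphisms.
\newblock {\em Math. Z.} 296:1185--1207, 2020.

\bibitem{barmal24}
P.G. Barrientos, D. Malicet.
\newblock Mostly contracting random maps.
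\newblock arXiv:2412.03729.

\bibitem{bax89}
P.H. Baxendale.
\newblock Lyapunov exponents and relative entropy for a stochastic flow of diffeomorphisms.
\newblock {\em Probab. Theory Related Fields} 81:521--554, 1989.

\bibitem{baxstr}
P.H. Baxendale, D.W. Stroock.
\newblock Large deviations and stochastic flows of diffeomorphisms.
\newblock {\em Probab. Theory Related Fields} 80:169--215, 1988.

\bibitem{benzha}
T. B\'enard, Z. Zhang.
\newblock Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime.
\newblock arXiv:2605.27008.

\bibitem{bbd}
J. Bochi, C. Bonatti, L.J. D\'{\i}az.
\newblock Robust vanishing of all Lyapunov exponents for iterated function systems.
\newblock {\em Math. Z.} 276:469--503, 2014.

\bibitem{bor20}
C. Bordenave.
\newblock A new proof of Friedman's second eigenvalue theorem and its extension to random lifts.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er.} 53:1393--1439, 2020.

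\bibitem{befr}
A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz.
\newblock Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method.
\newblock Preprint, 2025.

\bibitem{brolee}
A. Brown, H. Lee.
\newblock Exact dimensionality of hyperbolic stationary measures.
\newblock arXiv:2611.41830.

\bibitem{cra90}
H. Crauel.
\newblock Extremal exponents of random dynamical systems do not vanish.
\newblock {\em J. Dynam. Differential Equations} 2:245--291, 1990.

\bibitem{dewdol}
J. DeWitt, D. Dolgopyat.
\newblock Conservative coexpanding on average diffeomorphisms.
\newblock arXiv:2503.06855.

\bibitem{ddz}
J. DeWitt, D. Dolgopyat, Z. Zhang.
\newblock Ergodicity of (co)expanding on average random dynamical systems.
\newblock arXiv:2605.21199.

\bibitem{dolkri}
D. Dolgopyat, R. Krikorian.
\newblock On simultaneous linearization of diffeomorphisms of the sphere.
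\newblock {\em Duke Math. J.} 136:475--505, 2007.

\bibitem{ell23}
R. Elliott Smith.
\newblock Uniformly expanding random walks on manifolds.
\newblock {\em Nonlinearity} 36, 2023.

\bibitem{haimat}
M. Hairer, J.C. Mattingly.
\newblock Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing.
\newblock {\em Ann. of Math.} 164:993--1032, 2006.

\bibitem{hom18}
A.J. Homburg.
\newblock Synchronization in minimal iterated function systems on compact manifolds.
\newblock {\em Bull. Braz. Math. Soc.} 49:615--635, 2018. arXiv:1303.6054.

\bibitem{homnas}
A.J. Homburg, M. Nassiri.
\newblock Robust minimality of iterated function systems with two generators.
\newblock {\em Ergod. Th. Dyn. Systems} 34:1914--1929, 2014.

\bibitem{hum}
J.E. Humphreys.
\newblock {\em Introduction to Lie algebras and representation theory}.
\newblock Springer Verlag, 1972.

\bibitem{kalhun}
V.Yu. Kaloshin, B.R. Hunt.
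\newblock Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I.
\newblock {\em Ann. of Math.} 165:89--170, 2007.

\bibitem{kko}
V. Kleptsyn, Yu. Kudryashov, A. Okunev.
\newblock Classification of generic semigroup actions of circle diffeomorphisms.
\newblock arXiv:1804.00951.

\bibitem{klenal04}
V.A. Kleptsyn, M.B. Nalskii.
\newblock Contraction of orbits in random dynamical systems on the circle.
\newblock {\em Funct. Anal. Appl.} 38:267--282, 2004.

\bibitem{lej87}
Y. Le Jan.
\newblock \'Equilibre statistique pour les produits de diff\'eomorphismes al\'eatoires ind\'ependants.
\newblock {\em Ann. Inst. H. Poincar\'e Probab. Statist.} 23:111--120, 1987.

\bibitem{mal17}
D. Malicet.
\newblock Random walks on Homeo($S^1$).
\newblock {\em Commun. Math. Phys.} 356:1083--1116, 2017.

\bibitem{num78}
E. Nummelin.
\newblock A splitting technique for Harris recurrent Markov chains.
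\newblock {\em Z. Wahrsch. Verw. Gebiete} 43:309--318, 1978.

\bibitem{per91}
Y. Peres.
\newblock Analytic dependence of Lyapunov exponents on transition probabilities.
\newblock In {\em Lyapunov exponents}, Lecture Notes in Math. 1486, pages 64--80. Springer Verlag, 1991.

\bibitem{pescli}
Ya. Pesin, V. Climenhaga.
\newblock Open problems in the theory of non-uniform hyperbolicity.
\newblock {\em Discrete Contin. Dyn. Syst.} 27:589--607, 2010.

\bibitem{pot22}
R. Potrie.
\newblock A remark on uniform expansion.
\newblock {\em Rev. Un. Mat. Argentina} 64:11--21, 2022.

\bibitem{tsu05}
M. Tsujii.
\newblock Physical measures for partially hyperbolic surface endomorphisms.
\newblock {\em Acta Math.} 194:37--132, 2005.

\bibitem{via14}
M. Viana.
\newblock {\em Lectures on Lyapunov exponents}.
\newblock Cambridge University Press, 2014.

\end{thebibliography}
\end{document}
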